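\documentclass[10pt]{amsart}
\usepackage[text={475pt,660pt},centering]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\Hv}{\mathcal H}
\newcommand{\Bd}{\mathcal B}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title{Bose--Einstein condensation for the Bose--Hubbard model at large filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Bose--Hubbard model with hopping $J$, repulsion $U$, temperature $T$ and about $\rho$ particles per site. It is predicted to have a condensed phase, which gives way to a Mott insulator when the repulsion is strong. We prove off-diagonal long-range order, uniformly in the volume, for $\rho^{-1}\ll U/J\ll\rho$. The result holds for $T\ll J\rho$ in dimension $d\geq3$ and for $T=0$ in dimension two, and it allows an arbitrary external potential of size comparable to $U\rho$. The thresholds $U\asymp J\rho$ and $T\asymp J\rho$ are shown to be of the correct order.

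The proof has a parallel in the work of Dario and Wu on the Villain model: we write the correlation in the dual representation, pair the two signs of the source so that the first-order term cancels, and control the second-order term by annealed estimates. We combine these steps with an average over unpredictable paths. Reflection positivity in space is not used.
\end{abstract}

\section{Introduction}

This article concerns the Bose--Hubbard model, the standard model of interacting bosons on a lattice. Let $d\geq2$ and $L\geq 30$, and let $\Lambda:=(\Z/L\Z)^d$. The Hilbert space has an orthonormal basis indexed by the occupation numbers $n\in\{0,1,2,\ldots\}^\Lambda$. We write $a_z^\dagger,a_z$ for the creation and annihilation operators at the site $z$, and $n_z:=a_z^\dagger a_z$. For $J,U>0$, the Hamiltonian is
\begin{equation}\label{e.H}
H:=-J\sum_{\{z,z'\}:\,z\sim z'}\big(a_z^\dagger a_{z'}+a_{z'}^\dagger a_z\big)+\frac U2\sum_{z\in\Lambda}(n_z-\rho_z)^2 .
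\end{equation}
Up to an additive constant, this is the usual Hamiltonian with chemical potential $\mu$ and external potential $V$, where $\rho_z=(\mu-V_z)/U+\frac12$. Our only assumption on the real numbers $\rho_z$ is that, for some $\rho\geq1$,
\begin{equation}\label{e.rho}
\rho\leq\rho_z\leq2\rho\qquad\text{for all }z\in\Lambda .
\end{equation}
The Gibbs state at temperature $T=1/\beta$ is $\langle X\rangle:=Z^{-1}\Tr(Xe^{-\beta H})$, where $Z:=\Tr e^{-\beta H}$. For $T=0$, we take the limit $\beta\to\infty$ with $L$ fixed. Following Penrose and Onsager~\cite{PO}, one says that the system \emph{condenses} if the one-particle density matrix $(\langle a_x^\dagger a_y\rangle)_{x,y\in\Lambda}$ has an eigenvalue proportional to the volume.

Fisher, Weichman, Grinstein and Fisher~\cite{FWGF} predicted that, at low temperature, the model is a Mott insulator when $U/J$ is large and the filling is an integer, that it condenses when $U/J$ is smaller, and that the condensed phase survives in a random potential. Insulating phases at small hopping have been constructed rigorously~\cite{Ue,FFU}. The existence of the condensed phase is a long-standing problem (see~\cite{ALSSY,LSSY}), because the model has a continuous symmetry and is not known to be reflection positive in space. Our main result establishes this phase at large filling.

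\begin{theorem}\label{t.main}
For each $d\geq2$ and $\ep\in(0,1)$, there exists $c=c(d,\ep)>0$ with the following property. Assume~\eqref{e.rho} and
\begin{equation}\label{e.regime}
\frac1{c\rho}\leq\frac UJ\leq c\rho,\qquad 0\leq T\leq cJ\rho .
\end{equation}
Then $|\langle n_x\rangle-\rho_x|\leq\ep\rho$ for every $x\in\Lambda$. If $d\geq3$, then, for all $x,y\in\Lambda$,
\begin{equation}\label{e.main}
\langle a_x^\dagger a_y\rangle\geq(1-\ep)\sqrt{\rho_x\rho_y}.
\end{equation}
If $d=2$, then~\eqref{e.main} holds whenever $T|x-y|\leq cJ\rho$, and thus for all $x,y$ when $T=0$.
\end{theorem}

Testing the density matrix against the vector $(\sqrt{\rho_x})_{x\in\Lambda}$ gives the following consequence.

\begin{corollary}
Fix $J,U,V_0>0$, $\ep\in(0,1)$ and $T\geq0$, with $T=0$ if $d=2$. There exists $\mu_0$ such that, for every $\mu\geq\mu_0$, every $L\geq30$ and every potential with $\sup|V|\leq V_0$, the largest eigenvalue of the one-particle density matrix is at least $(1-\ep)\sum_z\langle n_z\rangle$.
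\end{corollary}

The second result shows that the two upper bounds in~\eqref{e.regime} can only be improved by a constant factor.

\begin{theorem}\label{t.upper}
There exists $c=c(d)>0$ such that $\langle a_x^\dagger a_y\rangle\leq c^{-1}\rho\, e^{-|x-y|}$ for all $x,y\in\Lambda$, provided that~\eqref{e.rho} holds, that $T\leq U\rho^2$, and that one of the following conditions is satisfied:
\begin{itemize}
\item[(a)] $1/(c\rho)\leq U/J\leq\rho$ and $T\geq J\rho/c$;
\item[(b)] all the $\rho_z$ are integers and $U/J\geq\rho/c$.
\end{itemize}
\end{theorem}

\begin{remark}
We comment on the scope of these statements.
\begin{itemize}
\item If $\rho_z\equiv\rho$ is a large integer, the two theorems show that the ground state passes from long-range order to exponential decay within a window $c\rho\leq U/J\leq C\rho$, in every dimension $d\geq2$. We do not prove that there is a single transition point in this window.
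\item The constants do not depend on $(\rho_z)$. The results therefore hold for every realisation of a random potential satisfying~\eqref{e.rho}.
\item Condition~\eqref{e.regime} forces $\rho\geq1/c$. We prove nothing at low density, for hard-core bosons, or in the canonical ensemble.
\end{itemize}
\end{remark}

For lattice bosons, the closest earlier results concern hard-core particles at half filling, which are equivalent to the spin-$\frac12$ XY model. Condensation was proved there by Dyson, Lieb and Simon~\cite{DLS} at low temperature in $d\geq3$, and by Kennedy, Lieb and Shastry~\cite{KLS} for the ground state in $d\geq2$. Aizenman, Lieb, Seiringer, Solovej and Yngvason~\cite{ALSSY} added a staggered potential and obtained a transition to an insulator. These proofs use reflection positivity together with a particle-hole symmetry that~\eqref{e.H} does not have. The model with infinite-range hopping was solved by Bru and Dorlas~\cite{BD}.

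Condensation in dilute or weakly interacting gases is a separate problem with a large literature, for which we refer to~\cite{LSSY} and to the renormalisation programme of Balaban, Feldman, Kn\"orrer and Trubowitz~\cite{BFKT}. In the regime~\eqref{e.regime} the gas is dense, and $U/J$ may be arbitrarily large. We are not aware of an earlier proof of condensation in this regime.

\subsection{Proof strategy and organisation}

Dario and Wu~\cite{DW} study the parallel correlation of the Villain model by means of the duality of Fr\"ohlich and Spencer~\cite{FS}, which turns spin insertions into sources for a dual field. They add the correlations corresponding to the two signs of a source, so that the first-order response cancels. The remaining second-order term has random coefficients, and they bound it with annealed estimates.

Our argument resembles this scheme, with the world lines of the bosons as the dual field. The cluster expansion and the Helffer--Sj\"ostrand equation of~\cite{DW} rely on the Gaussian form of the Villain weight and are not available here. We use a second moment argument, which is easiest to see on the Villain model itself.

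At inverse temperature $b$, duality gives $\langle\cos(\theta_x-\theta_y)\rangle=Z_1/Z_0$. Here $Z_k$ is the sum of $W(j):=e^{-\|j\|^2/2b}$ over the integer flows $j$ with divergence $k(\delta_x-\delta_y)$. Let $\gamma,\gamma'$ be independent copies of a random path from $x$ to $y$, regarded as unit flows. Summing over the flows with $k=1$, we have $Z_0=\sum_j\E W(j-\gamma)$. The Cauchy--Schwarz inequality then yields
\begin{equation}\label{e.toy}
Z_0^2\leq Z_1\sum_j\E\,\frac{W(j-\gamma)W(j-\gamma')}{W(j)}=Z_1Z_{-1}\,\E\, e^{(\gamma,\gamma')/b}.
\end{equation}
The terms linear in the source have disappeared. Only the mixed second difference of $\log W$ is left, and it is carried by the intersection of the two paths. In three or more dimensions, the paths can be chosen so that this intersection has an exponential moment, uniformly in $x$ and $y$. Long-range order for large $b$ follows.

Three difficulties arise for bosons. First, the weight vanishes when an occupation number is negative, and its second differences are small only where the site is well occupied. The paths must therefore avoid a random set of bad cells. Second, inserting one path changes the bad set seen by the other. Third, the two paths may use the same jump of a world line. The last two effects occur only where the paths come close to each other, and we absorb them in the exponential moment.

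Several ingredients come from earlier work. Paths with exponential intersection tails are due to Benjamini, Pemantle and Peres~\cite{BPP}, and our construction is a pinned variant of that of H\"aggstr\"om and Mossel~\cite{HM}. Such paths were used to prove order for classical spins by Abbe, Massouli\'e, Montanari, Sly and Srivastava~\cite{AMMSS} and by Garban and Spencer~\cite{GS}, through a Bayesian identity on the Nishimori line. The inequality~\eqref{e.toy} is related to the exact inequality of Regev and Stephens-Davidowitz~\cite{RS} for Gaussians on lattices. The insertion of an open world line is the basic move of the worm algorithm~\cite{PST}.

Section~\ref{s.prelim} collects the tools. Section~\ref{s.lower} reduces Theorem~\ref{t.main} to a second moment estimate, which is proved in Section~\ref{s.second}. Theorem~\ref{t.upper} is proved in Section~\ref{s.upper}. The two appendices contain the proofs of the results stated in Section~\ref{s.prelim}.

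\section{Preliminaries}\label{s.prelim}

We use three tools: the world-line representation, an annealed estimate for world lines in the presence of sources, and a random path whose independent copies rarely meet.

\subsection{General notation}

Distances on $\Lambda$ and on $\Z^\nu$ are measured in the $\ell^\infty$ norm, denoted by $|\cdot|$. The letter $C$ denotes a finite constant which depends only on $d$ and may change from line to line. For $r\in\{1,2\}$, a subset of $\Z^\nu$ is \emph{$r$-connected} if it is connected in the graph joining points at distance at most $r$. The number of $r$-connected sets of size $k$ containing a given point is at most $C^k$. We write $A^+$ for the set of points within distance $1$ of $A$.

The operator $H$ preserves the total number of particles. The corresponding sectors have finite dimension, and their weights decay like a Gaussian, so all the traces below converge. By continuity, it suffices to prove both theorems for $T>0$.

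\subsection{World lines}

Fix two distinct sites $x,y$, and let $(e_z)$ be the canonical basis of $\Z^\Lambda$. For $k\in\Z$, let $\Omega_k$ be the set of step functions $\omega:[0,\beta]\to\Z^\Lambda$ such that
\[
\omega(0)-\omega(\beta)=k(e_x-e_y),
\]
and such that each discontinuity lies in $(0,\beta)$ and has the form $e_{z'}-e_z$ with $z\sim z'$. We call such a discontinuity a \emph{jump} from $z$ to $z'$. The measure $d\omega$ is the counting measure on $\omega(0)$ and on the ordered list of jumps, times the Lebesgue measure on the ordered jump times. We regard time as periodic, with the sources placed at time $0$.

Let $M\geq1$ be an integer and set $\delta:=\beta/M$. A \emph{cell} is a pair $v=(z,i)\in\Lambda\times\Z/M\Z$. It represents the site $z$ during the window $I_i:=(i\delta,(i+1)\delta)$. We denote by $N_v(\omega)$ the number of jumps to or from $z$ during $I_i$, and we set
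\[
P_v(\omega):=\frac U4\int_{I_i}(\omega_z(t)-\rho_z)^2\,dt .
\]
The weight of the cell is
\begin{equation}\label{e.wv}
w_v(\omega):=e^{-2P_v(\omega)}\prod_t\big(J\max\{\omega_z(t-),\omega_z(t+)\}\big)^{1/2},
\end{equation}
where $t$ runs over the times of these $N_v$ jumps. We set $w_v:=0$ if $\omega_z$ is negative somewhere in $I_i$, and we let $w:=\prod_vw_v$. Thus $w(\omega)>0$ if and only if $\omega\geq0$.

Let $S_1$ be the operator which maps the basis vector $|n\rangle$ to $|n+e_x-e_y\rangle$ if $n_y\geq1$, and to $0$ otherwise. Let $S_{-1}:=S_1^*$ and $S_0:=1$. These three operators have norm at most one. Expanding $e^{-\beta H}$ in powers of the hopping gives, for $|k|\leq1$,
\begin{equation}\label{e.dual}
Z_k:=\int_{\Omega_k}w\,d\omega=\Tr(S_ke^{-\beta H}),\qquad
\langle a_x^\dagger a_y\rangle=\frac1Z\int_{\Omega_1}\sqrt{\omega_x(0)\,\omega_y(\beta)}\;w\,d\omega .
\end{equation}
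In particular $Z_0=Z$.

\subsection{An annealed estimate}

Set $U_*:=0$ if all the $\rho_z$ are integers, and $U_*:=U$ otherwise. The next proposition is proved in Appendix~\ref{a.annealed}.

\begin{proposition}\label{p.annealed}
Let $R\geq1$, and assume~\eqref{e.rho}, $2dRJ\leq U\rho$ and $T\leq U\rho^2$. Then $\langle n_z^2\rangle\leq25\rho^2$ for every site $z$. Moreover, for $|k|\leq1$, every $M\geq 1$ and every set $A$ of cells,
\begin{equation}\label{e.annealed}
\int_{\Omega_k}\prod_{v\in A}\big(R^{N_v/2}e^{P_v}\big)\,w\,d\omega\leq Z\big(Ce^{CRJ\rho\delta+U_*\delta}\big)^{|A|}.
\end{equation}
\end{proposition}

The right-hand side involves $Z$ even when $k\neq0$. This is what allows us to use the estimate before knowing that $Z_k$ is comparable to $Z$.

\subsection{Random paths}

For two finite paths in $\Z^\nu$, identified with their sets of vertices, we define the overlap
\[
\mathcal O(\gamma,\gamma'):=\sum_{v\in\gamma}e^{-\dist(v,\gamma')}\geq|\gamma\cap\gamma'| .
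\]
The next proposition is proved in Appendix~\ref{a.paths}.

\begin{proposition}\label{p.paths}
Let $\nu\geq3$. There exist $\theta_0>0$ and $C<\infty$, depending only on $\nu$, such that for all distinct $x,y\in\Z^\nu$ there is a random nearest-neighbour path $\gamma$ from $x$ to $y$ with the following properties.
\begin{itemize}
\item[(i)] The path stays within distance $|x-y|/10+3$ of the segment $[x,y]$.
\item[(ii)] For each $r\geq0$, at most $C(r+1)$ of its vertices lie within distance $r$ of $\{x,y\}$.
\item[(iii)] If $\gamma'$ is an independent copy of $\gamma$, then $\E\exp(\theta_0\mathcal O(\gamma,\gamma'))\leq2$.
\end{itemize}
\end{proposition}

The symbol $\E$ always refers to the randomness of these paths.

\section{Lower bound for the one-particle density matrix}\label{s.lower}

In this section we prove Theorem~\ref{t.main}, except for one estimate which is postponed to Section~\ref{s.second}. We may assume that $\ep\leq1/4$, and it is enough to obtain~\eqref{e.main} with $3\ep$ in place of $\ep$.

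\subsection{Setting up the problem}

We first choose a large number $\lambda_0=\lambda_0(d,\ep)\geq1$, and then choose $c$ small depending on $d$, $\ep$ and $\lambda_0$. Set
\[
M:=\lfloor\beta J\rho/\lambda_0\rfloor\geq1,\qquad\lambda:=J\rho\delta\in[\lambda_0,2\lambda_0],\qquad p:=e^{-\lambda}.
\]
The parameter $\lambda$ is the typical order of the number of jumps in a cell. By~\eqref{e.regime},
\begin{equation}\label{e.small}
\rho\geq1/c,\qquad U\delta\leq2\lambda_0c,\qquad J/U\leq c\rho,\qquad T\leq U\rho^2 .
\end{equation}
Proposition~\ref{p.annealed} with $R=e^2$ provides a constant $K=K(d)\geq2$ such that, for $|k|\leq1$,
\begin{equation}\label{e.expmom}
\int_{\Omega_k}\exp\Big(\sum_{v\in A}(N_v+P_v)\Big)w\,d\omega\leq Ze^{(K-1)\lambda|A|}.
\end{equation}
Take $k=0$ and a single cell. Under the probability measure $Z^{-1}w\,d\omega$, the variable $\omega(t)$ has the law of the occupation numbers in the Gibbs state, for every $t$. Jensen's inequality therefore gives
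\[
\langle(n_z-\rho_z)^2\rangle\leq4KJ\rho/U\leq\ep^2\rho^2 .
\]
This proves the first assertion of Theorem~\ref{t.main}, and also~\eqref{e.main} for $x=y$.

From now on $x\neq y$, and $m:=|x-y|\leq L/2$. Let $\nu:=\max\{d,3\}$.
\begin{itemize}
\item If $d\geq3$, we map $\Z^\nu$ onto the cells $\Lambda\times\{0\}$ of the first window.
\item If $d=2$, we map $\Z^3$ onto all the cells, the third coordinate being the index of the window. In this case, the hypothesis $Tm\leq cJ\rho$ gives $M\geq10m$.
\end{itemize}
We choose l\,ifts of $(x,0)$ and $(y,0)$ at distance $m$, which we still call $x$ and $y$. Let $Q\subseteq\Z^\nu$ be the set of points within distance $m/5+4$ of the segment $[x,y]$. Since $L\geq30$, the map above is injective on $Q$, and we identify $Q$ with a set of cells.

The \emph{bad} cells and the \emph{heavy} cells of a configuration are
\begin{align*}
\Bd(\omega)&:=\big\{v=(z,i)\in Q:\ N_v(\omega)>2K\lambda\ \text{ or }\ \min\nolimits_{I_i}\omega_z<\rho/2\big\},\\
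\Hv(\omega)&:=\big\{v\in Q:\ N_v(\omega)+P_v(\omega)>K\lambda\big\}.
\end{align*}
Markov's inequality and~\eqref{e.expmom} show that, for $|k|\leq1$ and every $A\subseteq Q$, including the empty set,
\begin{equation}\label{e.peierls}
\int_{\Omega_k}\mathbf 1_{\{A\subseteq\Hv(\omega)\}}\,w\,d\omega\leq Zp^{|A|}.
\end{equation}
Suppose that $v=(z,i)\in Q$ is not heavy. Then $(\omega_z-\rho_z)^2\leq4KJ\rho/U$ at some time of $I_i$, and $\omega_z$ jumps at most $K\lambda$ times in $I_i$. For $c$ small, \eqref{e.small} gives
\begin{equation}\label{e.light}
\sup_{I_i}|\omega_z-\rho_z|\leq2\sqrt{Kc}\,\rho+K\lambda\leq\ep\rho .
\end{equation}
Such a cell is therefore not bad. Moreover, it does not become bad if $\omega_z$ is changed by at most $1$ at each time and $N_v$ is changed by at most $2$.

\subsection{Avoiding the bad cells}

Let $\gamma$ be a realisation of the path of Proposition~\ref{p.paths}, and set $r(v):=\dist(v,\{x,y\})$. For $B\subseteq Q$, let $B[\gamma]$ be the union of the $1$-connected components of $B$ which meet $\gamma$. We say that $B$ is \emph{$\gamma$-admissible} if, for each $v\in\gamma\cap B$, the component of $v$ has at most $r(v)/10$ points. This property depends on $B$ only through $B[\gamma]$, and it implies that $x,y\notin B$.

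\begin{lemma}\label{l.detour}
If $B$ is $\gamma$-admissible, there is a self-avoiding nearest-neighbour path $\Gamma(\gamma,B)$ from $x$ to $y$ in $Q\setminus B$. It is contained in $\gamma\cup B[\gamma]^+$, and it can be chosen to depend only on $\gamma$ and $B[\gamma]$.
\end{lemma}

\begin{proof}
We use the following fact, due to Kesten; see Tim\'ar~\cite{Ti}. Let $F\subseteq\Z^\nu$ be finite and $1$-connected, and let $x\notin F$. Consider the points of $F^+\setminus F$ which can be joined to $x$ by a nearest-neighbour path avoiding $F$. Then these points form a set $\partial F$ which is connected for the nearest-neighbour graph.

Follow $\gamma$ until it first meets $B$, say at a point $v$ of the component $F$. The preceding vertex belongs to $\partial F$. The set $F$ lies in the cube of radius $|F|$ centred at $v$, while $x$ and $y$ lie outside this cube. Hence $x$ and $y$ are connected in the complement of $F$, and the vertex which follows the last visit of $\gamma$ to $F$ also belongs to $\partial F$. Join these two vertices within $\partial F$, which is disjoint from $B$, and continue along $\gamma$ in the same way. Finally, erase the loops.

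All the choices can be made by a fixed rule involving only $\gamma$ and $B[\gamma]$. The set $F^+$ lies within distance $r(v)/10$ of $v$, so it is contained in $Q$ by Proposition~\ref{p.paths}(i).
\end{proof}

An identity of the form $\Gamma=\Gamma(\gamma,B)$ will always include the requirement that $B$ is $\gamma$-admissible. Since $\Bd\subseteq\Hv$, the estimate~\eqref{e.peierls} and Proposition~\ref{p.paths}(ii) imply that, for $\lambda_0$ large,
\begin{equation}\label{e.admissible}
\frac1Z\int_{\Omega_0}\mathbf 1_{\{\Bd(\omega)\text{ is not }\gamma\text{-admissible}\}}\,w\,d\omega\leq\sum_{v\in\gamma}\ \sum_{k>r(v)/10}(Cp)^k\leq Cp .
\end{equation}

\subsection{Inserting a world line}

Let $\Gamma$ be a self-avoiding nearest-neighbour path from $x$ to $y$ in $Q$. A step of $\Gamma$ is \emph{horizontal} if it changes the site, and $s(\Gamma)$ denotes the number of horizontal steps. A \emph{timing} $\tau$ assigns to each horizontal step a time in the window of that step. The timings have total Lebesgue measure $\delta^{s(\Gamma)}$.

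The pair $(\Gamma,\tau)$ defines a curve in space-time, which starts from the site $x$ at time $0$ and ends at the site $y$ at time $0$. The curve crosses each horizontal step at the assigned time, and in between it moves in the time direction through the cells of $\Gamma$. Set $\varphi_z(t):=1$ if the curve passes through $(z,t)$ forwards in time, $\varphi_z(t):=-1$ if it passes backwards in time, and $\varphi_z(t):=0$ otherwise. We call $\varphi=\varphi_{\Gamma,\tau}$ a \emph{worm}.

A worm belongs to $\Omega_1$ and satisfies $|\varphi|\leq1$. It has one jump for each horizontal step, in the direction of that step. It vanishes outside the cells of $\Gamma$, and it has at most two jumps in each cell. The observation following~\eqref{e.light} therefore yields
\begin{equation}\label{e.stable}
\Bd(\omega)\cup\Bd(\omega+\varphi)\subseteq\Hv(\omega),\qquad\Bd(\omega+\varphi)\setminus\Gamma=\Bd(\omega)\setminus\Gamma .
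\end{equation}
We write $\varphi\sqsubset\sigma$ if every jump of $\varphi$ is a jump of $\sigma$. For fixed $\Gamma$, the map $(\omega,\tau)\mapsto\omega+\varphi$ translates the initial value and inserts $s(\Gamma)$ marked jumps. By the definition of the reference measure, for every measurable $F\geq0$,
\begin{equation}\label{e.insert}
\int_{\Omega_0}\int F(\omega+\varphi,\tau)\,d\tau\,d\omega=\int_{\Omega_1}\sum_{\tau:\,\varphi\sqsubset\sigma}F(\sigma,\tau)\,d\sigma .
\end{equation}

We now transport the weight from $\Omega_0$ to $\Omega_1$ by inserting a worm along a random path which avoids the bad cells. For $\sigma\in\Omega_1$, define
\[
\Phi(\sigma):=\E\sum_\Gamma\delta^{-s(\Gamma)}\sum_{\tau:\,\varphi\sqsubset\sigma}w(\sigma-\varphi)\,\mathbf 1_{\{\Gamma=\Gamma(\gamma,\Bd(\sigma-\varphi))\}} .
\]
If one of the terms is non-zero, then $\sigma-\varphi$ is non-negative everywhere and at least $\rho/2\geq 1$ on the cells of $\Gamma$. Hence $\Phi(\sigma)>0$ implies $w(\sigma)>0$. By~\eqref{e.insert} and~\eqref{e.admissible},
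\begin{equation}\label{e.first}
\int_{\Omega_1}\Phi\,d\sigma\geq(1-Cp)Z .
\end{equation}
The core of the argument is the following estimate.

\begin{proposition}\label{p.second}
Let $\theta:=C\big(U\delta+\lambda/\rho+1/\lambda\big)$, for a sufficiently large constant $C=C(d)$. If $\lambda_0$ is large and $c$ is small enough that $\theta\leq\min\{\theta_0,1/2\}$, then
\[
\int_{\Omega_1\cap\{w>0\}}\frac{\Phi^2}{w}\,d\sigma\leq2^{\theta/\theta_0}Z .
\]
\end{proposition}

\subsection{Proof of Theorem~\ref{t.main}}

The Cauchy--Schwarz inequality, \eqref{e.first} and Proposition~\ref{p.second} give
\[
(1-Cp)^2Z^2\leq Z_1\cdot2^{\theta/\theta_0}Z .
\]
By~\eqref{e.small}, we have $\theta\leq C(\lambda_0c+1/\lambda_0)$. Choosing first $\lambda_0$ large and then $c$ small, we obtain $Z_1\geq(1-\ep)Z$ and $2p\leq\ep$.

Suppose that neither of the cells $(x,0)$ and $(y,0)$ is heavy. Then~\eqref{e.light} gives $\omega_x(0)\geq(1-\ep)\rho_x$ and $\omega_y(\beta)\geq\omega_y(0)\geq(1-\ep)\rho_y$. From~\eqref{e.dual} and~\eqref{e.peierls}, we conclude that
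\[
\langle a_x^\dagger a_y\rangle\geq(1-\ep)\sqrt{\rho_x\rho_y}\,\Big(\frac{Z_1}{Z}-2p\Big)\geq(1-3\ep)\sqrt{\rho_x\rho_y}.\eqno\qed
\]

\section{Bounding the second moment using the mixed second difference}\label{s.second}

This section contains the proof of Proposition~\ref{p.second}. We first compute the second-order response of the weight to two worms. We then count the possible detours, change variables, and average over the heavy cells.

\subsection{Notation}

Let $\gamma_1,\gamma_2$ be independent copies of $\gamma$. Consider $\sigma\in\Omega_1$ and two worms $\varphi_i=\varphi_{\Gamma_i,\tau_i}\sqsubset\sigma$, and set
\[
\omega^1:=\sigma-\varphi_1,\qquad\omega^2:=\sigma-\varphi_2,\qquad\omega:=\sigma-\varphi_1-\varphi_2 .
\]
Let $\mathcal S$ be the set of oriented horizontal steps which belong to both paths and receive the same time in $\tau_1$ and $\tau_2$. We call the corresponding jumps \emph{shared}. A shared jump is present in $\sigma$, absent from $\omega^1$ and $\omega^2$, and present \emph{with the opposite direction} in $\omega$. In particular $\omega\in\Omega_{-1}$.

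We say that the triple $(\sigma,\varphi_1,\varphi_2)$ \emph{contributes} if $w(\omega^i)>0$ and $\Gamma_i=\Gamma(\gamma_i,\Bd(\omega^i))$ for $i=1,2$. Expanding the square, the integral in Proposition~\ref{p.second} is equal to
\begin{equation}\label{e.square}
\mathcal I:=\E\sum_{\Gamma_1,\Gamma_2}\delta^{-s(\Gamma_1)-s(\Gamma_2)}\int_{\Omega_1}\sum_{\tau_1,\tau_2}\frac{w(\omega^1)\,w(\omega^2)}{w(\sigma)}\,d\sigma,
\end{equation}
where the inner sum is restricted to contributing triples.

\subsection{The mixed second difference}

\begin{lemma}\label{l.hessian}
For every contributing triple,
\[
\frac{w(\omega^1)\,w(\omega^2)}{w(\sigma)}\leq w(\omega)\,\exp\Big(\big(U\delta+24K\lambda/\rho\big)|\Gamma_1\cap\Gamma_2|\Big)\Big(\frac4{J\rho}\Big)^{2|\mathcal S|}.
\]
Moreover, $N_v(\omega)\leq3K\lambda$ for every $v\in\Gamma_1\cap\Gamma_2$.
\end{lemma}

\begin{proof}
We compare $w_v(\omega^1)w_v(\omega^2)$ with $w_v(\sigma)w_v(\omega)$, one cell at a time. If $v\notin\Gamma_2$, then $\omega^2=\sigma$ and $\omega^1=\omega$ in $v$, so the two products are equal. The same is true if $v\notin\Gamma_1$. This is the cancellation of the first-order terms.

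Let $v=(z,i)\in\Gamma_1\cap\Gamma_2$. This cell is not bad for $\omega^1$. In $v$, the four configurations are therefore at least $\rho/2-2\geq\rho/4$, and any two of them differ by at most $2$. Furthermore, $\sigma$ and $\omega$ each have at most $2K\lambda+2\leq3K\lambda$ jumps in $v$. There are three kinds of factors in~\eqref{e.wv}.
\begin{itemize}
\item \emph{The potential.} Since the potential is quadratic, its contribution to the ratio of the two products is
\[
\exp\Big(U\int_{I_i}\varphi_{1,z}\,\varphi_{2,z}\,dt\Big)\leq e^{U\delta}.
\]
\item \emph{A jump of $\sigma$ which is not shared.} If it belongs to neither worm, it occurs twice in each product. If it belongs to one worm, it occurs once in each product. In both cases, it contributes at most $1+8/\rho$ to the ratio.
\item \emph{A shared jump.} It occurs only in $w_v(\sigma)w_v(\omega)$, where it contributes a factor at least $J\rho/4$.
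\end{itemize}
Each shared jump is seen by two cells, both of which belong to $\Gamma_1\cap\Gamma_2$. Multiplying over the cells proves the lemma.
\end{proof}

\subsection{Counting the detours}

The path $\Gamma_1$ is determined by $\omega^1=\omega+\varphi_2$, which depends on $\Gamma_2$, and conversely. Thus $\omega$, $\gamma_1$ and $\gamma_2$ need not determine the pair $(\Gamma_1,\Gamma_2)$. We now show that the ambiguity is confined to heavy regions close to both paths.

A set is said to be \emph{near} $\gamma_i$ if it meets $\gamma_i^+$. Let $\Hv_i$ be the union of the $2$-connected components of $\Hv(\omega)$ which are near $\gamma_i$. Let
\[
\mathcal D=\mathcal D(\omega,\gamma_1,\gamma_2):=\Hv_1\cap\Hv_2
\]
be the union of the components which are near both paths.

\begin{lemma}\label{l.count}
There is a set $\mathcal P(\omega,\gamma_1,\gamma_2)$ of at most $4^{|\mathcal D|}$ pairs of paths which contains $(\Gamma_1,\Gamma_2)$ for every contributing triple with $\sigma-\varphi_1-\varphi_2=\omega$. Each pair in this set satisfies
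\begin{equation}\label{e.overlap}
|\Gamma_1\cap\Gamma_2|\leq|\gamma_1\cap\gamma_2|+3^\nu|\mathcal D| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of pairs which arise from such triples. By~\eqref{e.stable}, we have $\Bd(\omega^i)\subseteq\Hv(\omega)$, and hence $\Bd(\omega^i)[\gamma_i]\subseteq\Hv_i$. Lemma~\ref{l.detour} then shows that $\Gamma_i$ is determined by $\gamma_i$ and $\Bd(\omega^i)\cap\Hv_i$, and that
\begin{equation}\label{e.tube}
\Gamma_i\subseteq\gamma_i\cup\Hv_i^+ .
\end{equation}
By~\eqref{e.stable} again, the sets $\Bd(\omega^1)$ and $\Bd(\omega)$ can differ only on $\Gamma_2\cap\Hv(\omega)$. This set is contained in $\Hv_2$, by~\eqref{e.tube}. Consequently $\Bd(\omega^1)\cap\Hv_1$ agrees with $\Bd(\omega)\cap\Hv_1$ outside $\mathcal D$, which leaves at most $2^{|\mathcal D|}$ possibilities for $\Gamma_1$. The same argument applies to $\Gamma_2$.

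Let now $v\in\Gamma_1\cap\Gamma_2$ with $v\notin\gamma_1\cap\gamma_2$. We apply~\eqref{e.tube} to both paths. If $v\in\gamma_1\cap\Hv_2^+$ or $v\in\gamma_2\cap\Hv_1^+$, then $v$ is within distance $1$ of a component near both paths. If $v\in\Hv_1^+\cap\Hv_2^+$, then $v$ is within distance $1$ of a point of $\Hv_1$ and of a point of $\Hv_2$, and these two points lie in the same $2$-connected component. In every case $v\in\mathcal D^+$, which gives~\eqref{e.overlap}.
\end{proof}

\subsection{Change of variables}

Fix $\Gamma_1$, $\Gamma_2$ and $\mathcal S$ in~\eqref{e.square}. The triple $(\sigma,\tau_1,\tau_2)$ is equivalent to the following data:
\begin{itemize}
\item the configuration $\omega\in\Omega_{-1}$;
\item for each step of $\mathcal S$, a marked jump of $\omega$ in the window of that step and in the opposite direction;
\item the times of the $s(\Gamma_1)+s(\Gamma_2)-2|\mathcal S|$ remaining horizontal steps.
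\end{itemize}
Passing from one description to the other translates the initial value, deletes some marked jumps and reverses the others. As in~\eqref{e.insert}, the measure $d\sigma\sum_{\tau_1,\tau_2}$ becomes the product of $d\omega$, the counting measure on the marks, and the Lebesgue measure on the remaining times.

By Lemma~\ref{l.hessian}, a contributing triple has at most $3K\lambda$ choices for each mark. After integration over the remaining times, the factor $\delta^{-s(\Gamma_1)-s(\Gamma_2)}$ is reduced to $\delta^{-2|\mathcal S|}$. Each step of $\mathcal S$ thus carries a factor at most
\[
3K\lambda\cdot\delta^{-2}\cdot\Big(\frac4{J\rho}\Big)^2=\frac{48K}{\lambda}.
\]
The two paths have at most $|\Gamma_1\cap\Gamma_2|$ common steps, so the sum over $\mathcal S$ is at most $(1+48K/\lambda)^{|\Gamma_1\cap\Gamma_2|}$. Set
\[
\eta:=U\delta+24K\lambda/\rho+48K/\lambda .
\]
If the constant in the definition of $\theta$ is large enough, then $\eta\leq\theta/2$, and in particular $e^\eta\leq2$. Lemmas~\ref{l.hessian} and~\ref{l.count} now give, with $b:=4\cdot2^{3^\nu}$,
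\begin{equation}\label{e.reduced}
\mathcal I\leq\E\int_{\Omega_{-1}}\sum_{(\Gamma_1,\Gamma_2)\in\mathcal P}e^{\eta|\Gamma_1\cap\Gamma_2|}\,w\,d\omega\leq\E\Big[e^{\eta|\gamma_1\cap\gamma_2|}\int_{\Omega_{-1}}b^{|\mathcal D|}\,w\,d\omega\Big].
\end{equation}

\subsection{Averaging over the heavy cells}

Fix $\gamma_1,\gamma_2$, and let $\mathcal F$ be the collection of $2$-connected subsets of $Q$ which are near both paths. The set $\mathcal D$ is a union of pairwise disjoint members of $\mathcal F$, all contained in $\Hv(\omega)$. We sum over all families of pairwise disjoint members of $\mathcal F$ and apply~\eqref{e.peierls} with $k=-1$. This gives
\[
\int_{\Omega_{-1}}b^{|\mathcal D|}\,w\,d\omega\leq Z\prod_{F\in\mathcal F}\big(1+(bp)^{|F|}\big)\leq Z\exp\Big(\sum_{F\in\mathcal F}(bp)^{|F|}\Big).
\]
Each $F\in\mathcal F$ contains a point within distance $1$ of some $v\in\gamma_1$, and then $\dist(v,\gamma_2)\leq2|F|$. Therefore, for $\lambda_0$ large,
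\[
\sum_{F\in\mathcal F}(bp)^{|F|}\leq\sum_{v\in\gamma_1}\ \sum_{k\geq\max\{1,\,\dist(v,\gamma_2)/2\}}(Cp)^k\leq Cp\,\mathcal O(\gamma_1,\gamma_2).
\]
Since $p\leq1/\lambda$, we may assume that $Cp\leq\theta/2$. Returning to~\eqref{e.reduced}, and using Jensen's inequality together with Proposition~\ref{p.paths}(iii), we obtain
\[
\mathcal I\leq Z\,\E\,e^{\theta\mathcal O(\gamma_1,\gamma_2)}\leq2^{\theta/\theta_0}Z .
\]
This completes the proof of Proposition~\ref{p.second}.\qed

\section{Proof of the upper bound}\label{s.upper}

Theorem~\ref{t.upper} follows from Proposition~\ref{p.annealed} and a Peierls argument. We choose first $R=R(d)$ large and then $c$ small, so that $2dRJ\leq U\rho$ in both cases (a) and (b). The case $x=y$ follows from $\langle n_x\rangle\leq5\rho$, so we assume that $x\neq y$. By~\eqref{e.dual} and the Cauchy--Schwarz inequality,
\[
\langle a_x^\dagger a_y\rangle^2\leq\frac{Z_1}Z\,\langle n_xS_1n_y\rangle\leq\frac{Z_1}Z\,\langle n_x^2\rangle^{1/2}\langle n_y^2\rangle^{1/2}\leq25\rho^2\,\frac{Z_1}Z .
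\]
It is thus sufficient to prove that $Z_1\leq Ce^{-2|x-y|}Z$. We distinguish two cases.

\smallskip
\emph{Case 1: $\beta RJ\rho\leq1$.} This always holds under (a). Take $M=1$, and call a cell \emph{excited} if $N_v\geq1$. We have $U_*\delta\leq1$ under (a), and $U_*=0$ under (b).

Consider the set of sites connected to $x$ by edges which carry a jump. The number of particles in this set is constant on $(0,\beta)$. For $\omega\in\Omega_1$, the set must therefore contain $y$.

\smallskip
\emph{Case 2: $\beta RJ\rho>1$.} Here (b) holds, so $U_*=0$. Take $M=\lfloor\beta RJ\rho\rfloor$, so that $1\leq RJ\rho\delta\leq2$ and $U\delta\geq1/(cR)\geq2\log R$. Call the cell $(z,i)$ \emph{excited} unless $\omega_z\equiv\rho_z$ on $I_i$.

Add the cells $(x,0)$ and $(x,-1)$ to the excited cells, and let $\mathcal K$ be their nearest-neighbour component. The two cells involved in a jump are both excited, so they are both in $\mathcal K$ or both outside it. Hence the increments of $\omega$ within the cells of $\mathcal K$ sum to zero. At a given site $z$, the cells of $\mathcal K$ form either the whole time circle or a union of arcs bordered by cells on which $\omega_z\equiv\rho_z$. The sum of the increments is therefore $0$ at every site $z\neq x,y$, and $-1$ at $x$. It follows that $\mathcal K$ contains a cell at the site $y$.

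\smallskip
In both cases, every $\omega\in\Omega_1$ has a self-avoiding path of $|x-y|$ excited cells which starts next to $(x,0)$ or $(x,-1)$. In both cases, an excited cell satisfies $R^{N_v/2}e^{P_v}\geq\sqrt R$. By~\eqref{e.annealed} and a union bound over the paths,
\[
Z_1\leq CZ\Big(\frac{C(2d+2)}{\sqrt R}\Big)^{|x-y|}\leq Ce^{-2|x-y|}Z,
\]
provided that $R$ is large enough.\qed

\appendix

\section{Annealed estimates for the world lines}\label{a.annealed}

We prove Proposition~\ref{p.annealed} in three steps. The first uses an energy-entropy balance inequality, and the third uses H\"older's inequality in the time direction, as in~\cite{FILS}.

\smallskip
\emph{Step 1. A moment bound.} Let $H'$ be the Hamiltonian~\eqref{e.H} restricted to a subset of $\Lambda$, with the $\rho_z$ replaced by numbers $\rho_z'\leq3\rho$. Let $\langle\cdot\rangle'$ be its Gibbs state. We claim that
\begin{equation}\label{e.moment}
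s^2:=\max_z\langle n_z^2\rangle'\leq25\rho^2 .
\end{equation}
Let $z$ attain the maximum. Take an eigenbasis of $H'$, with energies $E_i$ and Gibbs probabilities $\pi_i$, and let $X_{ji}$ be the matrix elements of $a_z$. Using $e^t\geq1+t$, we have
\[
\langle n_z\rangle'+1=\sum_{i,j}\pi_i|X_{ji}|^2e^{\beta(E_i-E_j)}\geq\langle n_z\rangle'+\beta\big\langle a_z^\dagger[a_z,H']\big\rangle' .
\]
Computing the commutator, we deduce that
\[
U\big\langle n_z(n_z-\rho_z'-\tfrac12)\big\rangle'\leq J\sum_{z'\sim z}\langle a_z^\dagger a_{z'}\rangle'+T .
\]
Both $\langle n_z\rangle'$ and $\langle a_z^\dagger a_{z'}\rangle'$ are at most $s$. Since $2dJ\leq U\rho$ and $T\leq U\rho^2$, we obtain $s^2\leq\frac92\rho s+\rho^2$. This implies~\eqref{e.moment}. The choice $H'=H$ gives the first assertion of the proposition.

\smallskip
\emph{Step 2. A comparison of partition functions.} For $G\subseteq\Lambda$, define $H^G$ by modifying~\eqref{e.H} as follows. The hopping across each edge $e$ is multiplied by $R^{|e\cap G|/2}$, and the potential at each site of $G$ is halved. We claim that
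\begin{equation}\label{e.compare}
\Tr e^{-\beta H^G}\leq Z\big(Ce^{C\beta RJ\rho+\beta U_*}\big)^{|G|}.
\end{equation}
Let $H_{\rm out}$ be the restriction of~\eqref{e.H} to $\Lambda\setminus G$. Discarding the world lines which have a jump across an edge meeting $G$, we find
\begin{equation}\label{e.below}
Z\geq\Tr e^{-\beta H_{\rm out}}\prod_{z\in G}\sum_{n\geq0}e^{-\beta U(n-\rho_z)^2/2}.
\end{equation}
For the bound in the other direction, we apply $a_z^\dagger a_{z'}+a_{z'}^\dagger a_z\leq n_z+n_{z'}$ on each edge meeting $G$. If $g_z$ denotes the number of neighbours of $z$ in $G$, this gives
\[
H^G\geq H'+\sum_{z\in G}\Big(\frac U4(n_z-\rho_z)^2-2dRJn_z\Big),\qquad H':=H_{\rm out}-RJ\sum_{z\notin G}g_zn_z .
\]
Up to an additive constant, $H'$ has the form considered in Step 1, with $\rho_z'=\rho_z+RJg_z/U\leq3\rho$. By the convexity of the logarithm of the partition function and~\eqref{e.moment},
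\[
\log\Tr e^{-\beta H'}-\log\Tr e^{-\beta H_{\rm out}}\leq\beta RJ\sum_{z\notin G}g_z\langle n_z\rangle'\leq10d\,\beta RJ\rho\,|G| .
\]
For $z\in G$, Young's inequality and $2dRJ\leq U\rho$ give
\[
2dRJn\leq\tfrac U8(n-\rho_z)^2+8dRJ\rho .
\]
Finally, comparison with integrals shows that
\[
\sum_{n\geq0}e^{-\beta U(n-\rho_z)^2/8}\leq C\big(1+(\beta U)^{-1/2}\big)\leq Ce^{\beta U_*}\sum_{n\geq0}e^{-\beta U(n-\rho_z)^2/2}.
\]
For the second inequality, keep only the terms with $n\geq\rho_z$. The $i$-th of these terms, counted from $i=0$, is at least $e^{-\beta U_*}e^{-\beta Ui^2}$. Combining these estimates with~\eqref{e.below} proves~\eqref{e.compare}.

\smallskip
\emph{Step 3. H\"older's inequality.} Let $G_i:=\{z:(z,i)\in A\}$. By the expansion which gives~\eqref{e.dual}, the left-hand side of~\eqref{e.annealed} is equal to
\[
\Tr\big(S_k\,e^{-\delta H^{G_{M-1}}}\cdots e^{-\delta H^{G_0}}\big).
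\]
Since $\|S_k\|\leq1$, H\"older's inequality for Schatten norms bounds this trace by $\prod_i\big(\Tr e^{-\beta H^{G_i}}\big)^{1/M}$. We conclude by~\eqref{e.compare}.\qed

\section{Random paths on the lattice}\label{a.paths}

We prove Proposition~\ref{p.paths}. After applying a symmetry of the lattice, we may assume that $x=0$ and that the first coordinate of $y$ is $m:=|y|$.

\smallskip
\emph{Step 1. Construction.} Let $h(t):=\max\{1-|t|,0\}$ and $\alpha_j:=2^{3j/4}/32$. Define
\[
f(t):=\sum_{j\geq0}\sum_k\alpha_j\,\xi_{jk}\,h(2^{-j}t-k).
\]
Here the $\xi_{jk}$ are independent and uniform on $[0,1]$, and the inner sum runs over the integers $k$ for which the tent $h(2^{-j}\cdot-k)$ is supported in $[0,m]$. The function $f$ vanishes at $0$ and $m$, and its Lipschitz constant is at most $\sum_j\alpha_j2^{-j}\leq1/5$. Let $g$ be an independent copy of $f$, and set
\[
u(t):=\frac tm\,y+\big(0,f(t),g(t),0,\ldots,0\big).
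\]
This curve is $6/5$-Lipschitz and stays within distance $m/10$ of $[0,y]$.

For $t=0,\ldots,m-1$, join $\lfloor u(t)\rfloor$ to $\lfloor u(t+1)\rfloor$ by a shortest lattice path, chosen by a fixed rule. Let $\gamma$ be the concatenation of these pieces. The piece with index $t$ has at most $2\nu+1$ vertices, all within distance $3$ of $u(t)$. Properties (i) and (ii) follow.

\smallskip
\emph{Step 2. The overlap.} We use primes for an independent copy. Let $v$ be a vertex of the piece $t$ of $\gamma$, and let $\ell:=\dist(v,\gamma')$. There is $t'$ such that $|u(t)-u'(t')|\leq\ell+6$. Comparing the first coordinates gives $|t-t'|\leq\ell+6$, and hence $|u(t)-u'(t)|\leq\frac{11}5(\ell+6)$. Therefore
\[
\mathcal O(\gamma,\gamma')\leq C\sum_{t=0}^mX_t,\qquad X_t:=\exp\Big(-\tfrac15|f(t)-f'(t)|-\tfrac15|g(t)-g'(t)|\Big).
\]
Let $\mathcal G_s$ be generated by all the primed variables, together with the unprimed variables whose tent does not vanish identically on $[0,s]$. Then $X_s$ is $\mathcal G_s$-measurable.

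Let $t\geq s$, and suppose that $r:=\min\{t-s,m-t\}\geq2$. Choose $j$ with $2^{j+1}\leq r<2^{j+2}$, and let $k$ be an integer nearest to $2^{-j}t$. The tent with indices $(j,k)$ is supported in $(s,m)$, and its value at $t$ is at least $1/2$. Condition on everything except the two coefficients of this tent in $f$ and $g$. Then $f(t)$ and $g(t)$ are independent, and each is uniform on an interval of length at least $\alpha_j/2$. It follows that
\[
\E[X_t\mid\mathcal G_s]\leq C\alpha_j^{-2}\leq C(1+r)^{-3/2}.
\]
The last bound is trivial when $r<2$. Summing over $t$, we obtain
\[
\sum_{t\geq s}\E[X_t\mid\mathcal G_s]\leq C_1,
\]
with $C_1$ independent of $s$ and $m$. By successive conditioning,
\[
\E\Big(\sum_tX_t\Big)^n\leq n!\sum_{t_1\leq\cdots\leq t_n}\E[X_{t_1}\cdots X_{t_n}]\leq n!\,C_1^n .
\]
Hence $\E\exp\big(\frac1{2C_1}\sum_tX_t\big)\leq2$, which proves (iii).\qed

\end{document}
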